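\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\M{\overline{M}}
\def\FM{\overline{\mathcal M}}
\def\bQ{\mathbb Q}
\def\bP{\mathbb P}
\def\bE{\mathbb E}
\def\d{\delta}
\def\l{\lambda}
\def\o{\omega}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[The canonical model of $\M_g$]{The canonical model of the moduli space of stable curves: the last contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all sufficiently large $g$ the canonical model of $\M_g$ has Picard number one, although its class group has rank $g/2+O(1)$. We also show that $\M_g$ has at least $g^{(3-o(1))g}$ minimal models. In particular, $\alpha=0$ is a critical value of the Hassett--Keel program, and the canonical model is not $\bQ$-factorial. These facts come from the strata of curves having a component of genus four or six with eight tails attached. We show that such strata are covered by $K$-trivial curves, and that no step of the minimal model program modifies their generic points.
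\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ever since $\M_g$ was shown to be of general type, one has wanted to know what its canonical model looks like. General type is established for $g\ge22$ \cite{HM,EH,FJP} and for $g=19,20$ \cite{Far}. In these genera \cite{BCHM} provides the projective variety
\[
X=\Proj\bigoplus_{m\ge0}H^0(\M_g,mK_{\M_g}),
\]
together with finitely many minimal models mapping to it.

For abelian varieties the answer is simple. Shepherd-Barron \cite{SB} proved that the canonical model of $\mathcal A_g$, $g\ge 12$, is the perfect cone compactification, on which both the Hodge class and the boundary are $\bQ$-Cartier. For curves, the program of Hassett and Keel approaches $X=\M_g(0)$ through the log canonical models $\M_g(\alpha)$ of $K_{\FM_g}+\alpha\d$. Hassett and Hyeon constructed the first contraction, at $\alpha=9/11$, and the first flip, at $\alpha=7/10$ \cite{HH1,HH2}. The second flip, at $\alpha=2/3$, is due to Alper, Fedorchuk, Smyth and van der Wyck (see \cite{AFS}), and Tasin and Viviani \cite{TV} study the program through $\Theta$-stability. All of this work starts from $\alpha=1$ and remains far from $X$.

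This paper concerns the other end of the program. For large $g$, we show that the only $\bQ$-Cartier classes on $X$ are the multiples of $K_X$, and that superexponentially many minimal models lie over $X$.

The geometry is as follows. Take a general curve of genus four with eight general points, and attach a general curve of large genus at each point. The curves of type $(3,3)$ on the canonical quadric through the eight points form a $\bP^7$. On a general line in this $\bP^7$ we have $\l=4$ and $\d_0=34$, while each of the eight separating boundary divisors has degree $-1$. Hence
\[
K_{\M_g}=13\cdot4-2\cdot34+2\cdot8=0.
\]
These are the numerical invariants of a standard flop. Curves of genus six on the quintic del Pezzo surface give a second example. As the genera of the tails vary, the resulting curve classes span a space of dimension about $g/2$.

The main difficulty is to show that these strata are not destroyed earlier in the minimal model program, whose steps are unknown. We do this without identifying the steps. Our argument gives neither an explicit bound on $g$ nor a modular description of $X$.

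Section~\ref{S:results} states the results and outlines the proofs. Section~\ref{S:age} collects estimates on automorphisms. Section~\ref{S:rational} controls the rational curves meeting our strata, and Section~\ref{S:eight} contains the computations in genus four and six. Section~\ref{S:mmp} follows the strata through the minimal model program, and Section~\ref{S:small} extends this to tails of small genus. The main theorems are deduced in Section~\ref{S:proofs}. We work over $\mathbb C$.

\section{Statement of results and plan of the proof}\label{S:results}

\subsection{The main theorems}
We identify $\bQ$-divisors on a moduli stack and on its coarse space, so that
\[
K:=K_{\M_g}=13\l-2\d-\d_1 .
\]
Pluricanonical forms on $\M_g$ extend to any resolution \cite[Theorem 1]{HM}. Let $\varphi:\M_g\dashrightarrow X$ be the birational contraction onto the canonical model.

\begin{thm}\label{T:pic}
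For $g\gg0$ we have $\Pic(X)\otimes\bQ=\bQ\cdot K_X$. The divisors contracted by $\varphi$ are among $\Delta_1,\dots,\Delta_{21}$, so the class group of $X$ has rank at least $\lfloor g/2\rfloor-19$.
\end{thm}

A \emph{minimal model} is a $\bQ$-factorial terminal projective variety $Y$ with $K_Y$ nef, together with a birational map $\M_g\dashrightarrow Y$. We count these up to isomorphisms compatible with the birational maps. For general upper bounds on such counts, see \cite{MST}.

\begin{thm}\label{T:count}
As $g\to\infty$, the number of minimal models of $\M_g$ is at least $g^{(3-o(1))g}$.
\end{thm}

\begin{coro}\label{C:wall}
For $g\gg0$, neither $\l$ nor $\d$ is $\bQ$-Cartier on $X$. Thus $X$ is not the coarse space of a smooth Deligne--Mumford stack, and $\M_g(\alpha)\dashrightarrow X$ is not an isomorphism for any rational $\alpha\in(0,1]$.
\end{coro}

\subsection{Star strata}
\begin{defn}
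Let $\tau=(k;i_1,\dots,i_n)$ with $k\ge4$ and $k+\sum i_j=g$, and put $T=\prod_j M_{i_j,1}$. For $t\in T$, attaching the $n$ tails given by $t$ defines a map $\M_{k,n}\to\M_g$. Its image is the \emph{slice} $F_t$. The closure of the union of the slices is the \emph{star stratum} $S_\tau$.

We call $\tau$ \emph{nonresonant} if
\[
i_j-\sum_{l\in J}i_l\notin\{0,\dots,k\}\qquad\text{whenever }j\notin J,
\]
except that the value $k$ is allowed when $J$ is the complement of $\{j\}$. We call $\tau$ \emph{admissible} if moreover every $i_j$ is at least the constant $i(k,n)$ of Proposition~\ref{P:slice}.
\end{defn}

For nonresonant $\tau$ the $i_j$ are distinct, and $\Delta_{i_j}$ pulls back to $-\psi_j$ on $\M_{k,n}$. Put $i_0=\max\{i(4,8),i(6,8),22\}$.

\begin{thm}\label{T:strata}
The stratum $S_\tau$ is not contained in the stable base locus of $K$ in the following cases:
\begin{enumerate}
\item $\tau=(h;i_1,\dots,i_8)$ is admissible and $h\in\{4,6\}$;
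\item $\tau=(4;i,i_1,\dots,i_7)$, where $1\le i<i_0$, the divisor $\Delta_i$ is not contracted by $\varphi$, and $(i+4;i_1,\dots,i_7)$ is admissible.
\end{enumerate}
\end{thm}

\subsection{Roadmap}
\begin{enumerate}
\item A subvariety of $M_g$ of bounded codimension is not uniruled when $g$ is large. It follows that a rational curve meeting a very general slice lies in that slice.
\item The divisors $-\Delta_{i_j}$ are nef on the slices. By (1) and the negativity lemma, the canonical class of a birational model restricts on a slice to at least $K_{\rm slice}+\sum\psi_j$.
\item This last class is effective for $(k,n)=(4,8)$ and $(6,8)$. So no $K$-negative contraction touches the generic point of $S_\tau$.
\item For a tail of small genus, (1) is not available. We use instead the positivity of the N\'eron--Tate height and of the Hodge bundle.
\end{enumerate}
Steps (1)--(3) already give Theorem~\ref{T:count} and bound the Picard number independently of $g$. Step (4) brings it down to one.

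We use the following terms. A subvariety of $\M_g$ \emph{survives} on a birational model $Y$ if $\M_g\dashrightarrow Y$ is an isomorphism at its generic point. If $D$ is a $\bQ$-Cartier divisor and $V$ is a normal projective birational model, the \emph{trace} $D_V$ is obtained by pulling $D$ back to a common resolution and pushing forward to $V$.

A \emph{test curve} for a morphism from $V$ which is not generically finite is a general complete intersection curve in a general fibre. It avoids any given closed set of codimension two and lies in no given divisor. In particular, the degree of $D_V$ on it equals the degree of $D$.

\section{Automorphisms and discrepancies}\label{S:age}

Consider an arc with coordinate $z$ in a coarse moduli space, whose general point has no automorphisms. It lifts to the stack over the disc with coordinate $z^{1/e}$. Here $e$ is the order of the \emph{monodromy} $\sigma$, an automorphism of the limit curve. We normalize orders of vanishing by $\ord z=1$. The \emph{thickness} of a node is the order of its smoothing parameter.

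An equivariant bundle on this disc has a basis $v_a$ such that $z^{\beta_a}v_a$ is invariant, with $0\le\beta_a<1$. The $\beta_a$ are its \emph{exponents}, and their sum is its \emph{age}. The age of $\sigma$ means that of the tangent bundle of the moduli stack.

Let $g\ge4$ and $\sigma\ne1$. By \cite[Theorem 2]{HM}, either $\age\sigma\ge1$, or $\sigma$ rotates an elliptic tail and has order at most $6$ and age at least $1/2$. In both cases
\begin{equation}\label{E:RT}
\age\sigma\ge1-3\ord\d_1 .
\end{equation}

\begin{lemma}\label{L:smallage}
For every $A$ there is a constant $C_A$ with the following property. Let $\sigma$ be an automorphism of age at most $A$ of a disjoint union of stable curves of genus at least three. Then $\sigma$ has order at most $C_A$, and it is the identity outside a subcurve on which $\o$ has degree at most $C_A$.
\end{lemma}

\begin{proof}
As a representation, the deformation space is the sum of one line for each node and of the spaces $H^0(\Gamma,\o_\Gamma^2(\Sigma))^\vee$. Here $\Gamma$ is a normalized component with special points $\Sigma$. Put $\chi=\deg\o_\Gamma(\Sigma)$; the summand has dimension at least $\chi-1$.

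A cycle of $m$ summands of dimension $d$ contributes at least $d(m-1)/2$ to the age. A moved component without moduli carries a moved node. This bounds the number of moved nodes and the total degree of the moved components.

Suppose $\sigma$ preserves $\Gamma$ and has order $m>1$ on it. The system $|\o_\Gamma^2(\Sigma)|$ separates any $\chi-1$ points. Applying this to pairs $x,\sigma x$ shows that at least $r=\lfloor(\chi-1)/2\rfloor$ exponents are nonzero. Each eigenspace consists of the sections of a line bundle of degree at most $2\chi/m$ on the quotient. Since $m\le42\chi$, its dimension is at most $44\chi/m$. The exponents are multiples of $1/m$, so they add up to at least $r^2/(88\chi)$. This bounds the total degree of such components with $\chi\ge3$.

If $\chi\le2$ and the component carries no moved node, it is an elliptic bridge or an elliptic tail, possibly nodal. A bridge contributes at least $1/4$. A tail contributes at least $1/6$ through its node, unless it is attached to a component already counted. So $\sigma$ is supported on a subcurve of bounded degree, and this also bounds its order.
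\end{proof}

Let $\mathcal X$ be a fibre power of the universal curve over $\FM_h$, $h\ge4$. Let $\o_j$ be the relative dualizing sheaf of the $j$th factor. We pull back $\l$, $\d$, $\d_i$ from $\FM_h$. Then $(\mathcal X,\d)$ is log smooth and $K_{\mathcal X}=13\l-2\d+\sum\o_j$. The log tangent bundle has graded pieces $(\pi_*\o^2)^\vee$ and $\o_j^\vee$.

\begin{lemma}\label{L:disc}
Let $V$ be a normal projective variety birational to $\mathcal X$, and write $K_V=(K_{\mathcal X})_V+\sum a(Z)Z$. Along a general arc transverse to $Z$, let $\beta$ be the age of the log tangent bundle. Then
\[
a(Z)\ge\ord\d+\beta-1\qquad\text{and}\qquad a(Z)\ge-3\ord\d_1 .
\]
The same holds for products of such stacks.
\end{lemma}

\begin{proof}
Let $\eta_a$ be the dual eigenbasis of logarithmic one-forms. The form $z^{-\beta_a}\eta_a$ is invariant, and as a logarithmic form it has a pole of order less than one. So it is a regular logarithmic form on $(V,Z)$. Taking the wedge product gives the first inequality.

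For the second, suppose first that $\sigma=1$. Then either $\ord\d\ge1$, or $\mathcal X$ is smooth at the centre of $Z$; in both cases $a(Z)\ge0$. Suppose $\sigma\neq1$. An orbit of $m$ nodes of thickness $\ell$ contributes $m\ell+(m-1)/2$ to $\ord\d+\beta$, and at most this much to the age of $\sigma$ on $\FM_h$. Hence $\ord\d+\beta$ is at least that age, and \eqref{E:RT} applies.
\end{proof}

\section{Rational curves in bounded codimension}\label{S:rational}

\subsection{Multiplicities of the Eisenbud--Harris divisors}
Let $\mathfrak D$ be the Brill--Noether divisor if $g+1$ is composite, and the Petri divisor otherwise \cite[Theorems 1, 2]{EH}. Scale it to have class $a\l-\d_0-\sum b_i\d_i$. Then $a$ and $b_1$ tend to $6$ as $g\to\infty$. For $g\ge24$ we have $a\le13/2$ and $b_i\ge5$.

Moreover $b_i\le ib_1$. Indeed, $\mathfrak D$ does not contain the locus of rational curves with $g$ elliptic tails \cite{EHP}. Its pull-back to $\M_{0,g}$ has boundary coefficients $b_1i(g-i)/(g-1)-b_i$, and these are nonnegative by \cite{KMc}.

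\begin{prop}\label{P:mult}
Fix $c$. For $g\gg0$, the multiplicity of $\mathfrak D$ along a subvariety $Z\subset M_g$ of codimension $c$ is bounded in terms of $c$ alone.
\end{prop}

\begin{proof}
\emph{Step 1: the class $[Z]\in H^{2c}(M_g,\bQ)$ is nonzero.} Otherwise $[\overline Z]$ is a sum of classes pushed forward from the normalized boundary divisors \cite[8.2.8]{Del}. The class $\l_g\l_{g-1}$ vanishes on these \cite{Fab}. So it suffices to show that
\[
\int_{\overline Z}\l_g\l_{g-1}\l^{g-2-c}>0 .
\]
This number is the integral over $Z$ of the Chern forms of the Hodge metric \cite[5.20]{Kol85}.

At a curve $C$, choose a unitary basis $\theta_j$ of $H^0(K_C)$, and view $a_{jl}=\theta_j\theta_l$ as a cotangent vector. The curvature is a multiple of $(\sum_m a_{jm}\wedge\bar a_{lm})$. Expanding the determinant shows that $c_g$ is a positive multiple of the average, over unitary bases, of the positive form attached to $\bigwedge_l a_{1l}$. Modulo the $a_{1l}$, the same formula applies to $c_{g-1}$. Thus $c_g\wedge c_{g-1}$ is a positive multiple of the average of the positive forms attached to
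\[
\bigwedge_{l\ge1}a_{1l}\wedge\bigwedge_{l\ge2}a_{2l}.
\]
A general $C\in Z$ is not hyperelliptic, so $c_1$ is K\"ahler there. It remains to find a pencil $W\subset H^0(K_C)$ such that $W\cdot H^0(K_C)$ has dimension $2g-1$ and meets the conormal space of $Z$ trivially.

Let $Q$ be a general effective divisor of degree $c$. The conormal space meets $H^0(2K_C-Q)$ trivially, and $|K_C-Q|$ is base point free. Let $W$ be a base point free pencil in it. The kernel of $W\otimes H^0(K_C)\to H^0(2K_C-Q)$ is $H^0(Q)$, which is one-dimensional, as required.

\emph{Step 2: $\overline Z$ meets every slice $F$ of type $(k;g-k)$, where $k=6c+4$.} By Harer stability \cite{Har}, $H_{2c}(M_g,\bQ)$ is spanned by compact families of genus $k$ surfaces with one boundary circle, glued to a fixed surface. Plumbing with a small parameter puts such a family in any given neighbourhood of $F$. By Step 1, $Z$ meets every such neighbourhood.

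\emph{Step 3.} A general $F$ is not contained in $\mathfrak D$. The class of $\mathfrak D|_F$ on the fixed stack $\FM_{k,1}$ is bounded, since $a,b_1,\dots,b_k$ are. So the multiplicity of $\mathfrak D|_F$ is bounded at every point. Apply upper semicontinuity at a point of $\overline Z\cap F$.
\end{proof}

\subsection{Subvarieties of bounded codimension}
\begin{prop}\label{P:uniruled}
Fix $c$ and $r$. For $g\gg0$, no subvariety $Z\subset M_g^r/\mathfrak S_r$ of codimension at most $c$ is uniruled.
\end{prop}

\begin{proof}
Implied constants depend only on $c$ and $r$. Put $\mathcal N=[\FM_g^r/\mathfrak S_r]$, and let $\l$, $\d_i$, $\kappa=12\l-\d$ and $\mathfrak D$ denote the sums over the factors. Suppose $\bP^1\times U\to\overline Z$ is dominant and generically finite. A general member lifts to a representable map $f:\mathcal R\to\mathcal N$ from an orbifold line. We write $\l,\d,\kappa$ also for the degrees on $\mathcal R$. Then $\l>0$ and $0\le\d,\kappa\le12\l$.

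Let $\Omega=f^*\Omega_{\mathcal N}$, a subsheaf of $\pi_*\o^2$ of degree $13\l-2\d$. Let $N\subset\Omega$ be the saturation of the conormal bundle of $Z$, and put $\mathcal T=(\Omega/N)^\vee$.

Near an orbifold point $P$, choose coordinates $(z,u)$ on $\bP^1\times U$ in which the orbifold locus is $z=0$. The fields $z\partial_z$ and $\partial_{u_j}$ give invariant regular sections of $\mathcal T$. Taking their determinant, we get
\begin{equation}\label{E:T}
\deg\mathcal T\ge2+\sum_P(\age_P\mathcal T-1).
\end{equation}

Call $P$ \emph{small} if $\age\sigma_P<c+1$. The other terms of the sum are nonnegative. By Lemma~\ref{L:smallage}, the fibre over a small point is singular and $\sigma_P$ has bounded order. So there are $O(\d)$ small points.

Enlarge $N$ at each small point by replacing its eigenbasis $v_a$ with $z^{-\beta_a}v_a$, where the $\beta_a$ are the exponents of $N^\vee$. The resulting bundle $N'$ has degree $\deg N+\sum_{\rm small}\age_PN^\vee$. Each $z^{-\beta_a}v_a$ is an invariant rational section of $\o^2$ with poles of order less than one. It is therefore regular along every component of the fibre that $\sigma_P$ fixes pointwise.

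Now let $\mathcal L$ be a line subbundle of $N'$ on a finite cover of $\mathcal R$, with degrees normalized by the degree of the cover. It gives a rational section of $\o^2\otimes\mathcal L^{-1}$ which is nonzero on some component of the total space. The poles lie on the subcurves of Lemma~\ref{L:smallage}. Intersecting with the nef class $\o$ gives
\[
(2g-2)\deg\mathcal L\le2\kappa+O(\d).
\]
The maximal slope of a bundle is the supremum of such normalized degrees. Hence $\deg N'\le O(\l/g)$. The same argument without poles gives $\mu_{\max}(\Omega)\le\kappa/(g-1)$. With \eqref{E:T} and \eqref{E:RT} we find
\begin{equation}\label{E:upper}
13\l-2\d\le\deg N'-\sum_{\rm small}(\age\sigma_P-1)\le O(\l/g)+3\d_1 .
\end{equation}

Suppose an integral divisor $D$ has multiplicity $m$ along $Z$. Then the $m$-jet of its equation is a nonzero section of $\Sym^m\Omega\otimes f^*\mathcal O(D)$, so $\deg f^*D\ge-m\,\mu_{\max}(\Omega)$. Proposition~\ref{P:mult} thus gives $\deg f^*\mathfrak D\ge-O(\l/g)$. For large $g$ we have $a\le25/4$, so
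\[
13\l-2\d-3\d_1\ge\l/2+2\deg f^*\mathfrak D\ge\l/2-O(\l/g).
\]
This contradicts \eqref{E:upper}.
\end{proof}

\subsection{Rational curves meeting a slice}
\begin{prop}\label{P:slice}
There is a constant $i(k,n)$ with the following property. Let $\tau$ be nonresonant with all $i_j\ge i(k,n)$, and let $t\in T$ be very general. Then every rational curve in $\M_g$ that meets $F_t$ is contained in $F_t$.
\end{prop}

\begin{proof}
Otherwise there is an irreducible family of rational curves, each meeting a slice $F_t$ without lying in it, such that $t$ ranges over a dense subset of $T$. The variety they sweep out has dimension at least $\dim T$, hence codimension at most $c=3k-3+2n$. Its general point is a curve with at most $c$ nodes. Call a component of this curve \emph{large} if its geometric genus is at least $i(k,n)$, which we take to exceed $k$.

There are at most $n$ large components, since each specializes to a subcurve containing a tail. The normalizations of those of a given genus $\gamma$ fill a subvariety of $M_\gamma^r/\mathfrak S_r$ of codimension at most $c$. If $i(k,n)$ is big enough, Proposition~\ref{P:uniruled} shows that they are constant along a general curve of the family. Specializing to $F_t$, we see that they are exactly the $n$ tails $(C_j,y_j)$.

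The tails have distinct genera and no automorphisms. So the special points on $C_j$ define a map $\bP^1\to\Sym^mC_j$ with $m\le2c$. We may assume that the gonality of $C_j$ exceeds $2c$, and then this map is constant. At the point of $F_t$ its value is $my_j$, while its general value is reduced. Hence $m=1$, and the rational curve lies in $F_t$.
\end{proof}

\section{Computations on eight-pointed curves}\label{S:eight}

Let $h\in\{4,6\}$, and put $d_4=34$ and $d_6=47$. We combine covering pencils with the Petri divisor and Logan's determinants \cite{Log}. Similar combinations give intermediate Kodaira dimensions in \cite{FV}.

\subsection{The pencils}\label{SS:pencil}
A general curve of genus $h$ lies in $|\mathcal O(3,3)|$ on a smooth quadric if $h=4$, and in $|-2K|$ on the quintic del Pezzo surface if $h=6$. Both systems are very ample of dimension $15$. Take a general pencil and mark eight of its $18$, respectively $20$, base points. These pencils cover $\M_{h,8}$. Their members are irreducible and nodal, and
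\[
\l=h,\qquad\d_0=d_h,\qquad\psi_j=1 .
\]
The members have no pointed automorphisms, since the eight points are in general position in canonical space.

Attaching general tails of distinct genera, we obtain curves $B=B_\tau$ covering $S_\tau$, with
\begin{equation}\label{E:B}
\Bigl(a\l-\sum_{i\ge0} b_i\d_i\Bigr)\cdot B=ha-d_hb_0+\sum_{j=1}^8b_{i_j}.
\end{equation}
Here we set $b_i=b_{g-i}$ for $i>g/2$. In particular $K\cdot B=0$ when all $i_j>1$.

\subsection{An effective divisor}
Let $\mathcal X$ be the eighth fibre power of the universal curve over $\FM_h$. A multiple of the Petri divisor \cite{EH} has class
\[
P=(13+16/h)\l-2\d_0-\sum_{i\ge1} p_i\d_i,\qquad p_i\ge7 .
\]
For $I\subset\{1,\dots,8\}$ of size $h$, the evaluation map $\bE\to\bigoplus_{j\in I}\o_j$ on the Hodge bundle degenerates along a divisor $D_I\sim\sum_I\o_j-\l$. Let $D$ be $16/h$ times the average of the $D_I$. Then
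\begin{equation}\label{E:R}
K_{\mathcal X}+\sum\o_j\ \sim_\bQ\ R:=P+D+\sum_{i\ge1}(p_i-2)\d_i .
\end{equation}
On $\M_{h,8}$, put $\psi=\sum\psi_j$. Then $\psi-\sum\o_j=\sum_J|J|\,\d_{0,J}$ is effective and supported on rational tails.

\begin{prop}\label{P:eff}
Let $V$ be a normal projective variety birational to $\M_{h,8}$, and let $C\subset V$ be a test curve. Then $(K_V+\psi_V)\cdot C\ge0$. If equality holds, the image of $C$ in any slice is numerically a positive multiple of $B$.
\end{prop}

\begin{proof}
By Lemma~\ref{L:disc} and \eqref{E:R}, $K_V+\psi_V$ is equivalent to an effective divisor plus the trace of
\[
P+D+2\sum_{i\ge1}\d_i+\sum_J|J|\,\d_{0,J}.
\]
If its degree on $C$ is zero, then $P$, all the $D_I$ and all separating boundary divisors have degree zero. This forces $\psi_j=\o_j=\l/h$ and $\d_0=d_h\l/h$ on $C$.
\end{proof}

The next estimate is needed only in Section~\ref{S:small}.

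\begin{lemma}\label{L:twisted}
Let $h=4$. For an arc in $\mathcal X$ with monodromy $\sigma\neq1$, we have
$\beta+\ord D+2\ord\d_1\ge1$.
\end{lemma}

\begin{proof}
Let $\gamma_1$, $\gamma_2$, $\epsilon_j$ be the ages of $\bE^\vee$, $(\pi_*\o^2)^\vee$, $\o_j^\vee$, so that $\beta=\gamma_2+\sum\epsilon_j$. In eigenbases, each entry of the evaluation matrix has order at least the difference of the two exponents. Hence $\ord D_I\ge\gamma_1-\sum_I\epsilon_j$, and
\[
\ord D\ge\tfrac12\ord D\ge2\gamma_1-\sum\epsilon_j .
\]
So $\beta+\ord D\ge\gamma_2+2\gamma_1$, and we may assume $\gamma_1<1/2$. Squaring eigenforms then gives $\gamma_2\ge2\gamma_1$, so we may assume $\gamma_1<1/4$.

The action of $\sigma$ on $H^0(\o)$ is faithful \cite[1.13]{DM}. Its eigenvalues, together with their complex conjugates, form a Galois-stable set. For every $m\ge3$ other than $6$ there is an integer prime to $m$ in $[m/4,m/2)$. Hence there is just one nonzero exponent, equal to $1/6$, and $\gamma_2+2\gamma_1\ge2/3$.

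By Riemann--Hurwitz this exponent comes from a component of geometric genus one, rotated with order six. Moving a special point of that component would create another nontrivial eigenvalue. So it has only one special point and is a tail. Thus $\ord\d_1\ge1/6$.
\end{proof}

\section{The minimal model program along a star stratum}\label{S:mmp}

\subsection{Adjunction to a slice}
\begin{lemma}\label{L:adj}
Let $\tau$ be admissible. Let $Y$ be a $\bQ$-factorial klt projective model of $\M_g$ on which $S_\tau$ survives. Let $V$ be the normalization of the strict transform of a very general slice $F$. Then
\[
-(\Delta_{i_j})_Y|_V\sim_\bQ(\psi_j)_V+\Gamma_j,\qquad
K_Y|_V\sim_\bQ K_V+\psi_V+\Gamma_0+\sum_{j=1}^n\Gamma_j .
\]
The divisors $\Gamma_0,\dots,\Gamma_n$ are effective. They vanish where $Y$ is isomorphic to the automorphism-free locus of $\M_g$.
\end{lemma}

\begin{proof}
Let $p:W\to\M_g$ and $q:W\to Y$ be a common resolution which is an isomorphism over that open set. The fibres of $q$ are rationally chain connected \cite[Corollary 1.5]{HMc}. By Proposition~\ref{P:slice},
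\begin{equation}\label{E:fibre}
p(q^{-1}(y))\subset F
\end{equation}
for every point $y$ of the strict transform of $F$.

Put $G_j=p^*\Delta_{i_j}-q^*(\Delta_{i_j})_Y$. This divisor is $q$-exceptional. By \eqref{E:fibre} and the nefness of $\psi_j$, the divisor $-G_j$ is nef on $q^{-1}(y)$. Choose an exceptional divisor $E$ with $-E$ relatively ample. For each $\epsilon>0$, the divisor $-G_j-\epsilon E$ is ample over a neighbourhood of $y$. There $G_j+\epsilon E\ge0$, by the negativity lemma. Letting $\epsilon\to0$, we see that $G_j$ is effective near $q^{-1}(y)$. Restricting it to the slice and pushing forward to $V$ gives $\Gamma_j$.

At its generic point, $S_\tau$ is the transverse intersection of the $\Delta_{i_j}$. Apply divisorial adjunction $n$ times to $K_Y+\sum(\Delta_{i_j})_Y$. On the normalized strict transform of $S_\tau$, we obtain its canonical class plus an effective different \cite[Proposition 4.5]{Kol}. By \eqref{E:fibre}, the rational map from this variety to $T$ is a morphism near $V$. Restricting to the fibre $V$ gives $\Gamma_0$.
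\end{proof}

\subsection{Negative contractions}
Take a resolution of $\M_g$ which is an isomorphism over the smooth locus, and run a minimal model program with scaling \cite{BCHM}. Let $Y_0$ be the resulting minimal model. Its canonical class is semiample. So a stratum which survives on $Y_0$ is not in the stable base locus of $K$.

\begin{proof}[Proof of Theorem~\ref{T:strata}(1)]
Suppose $S_\tau$ survives on an intermediate model $Y$ and lies in the exceptional locus of the next contraction $\rho$. This locus is covered by contracted rational curves \cite{Kaw}. By Proposition~\ref{P:slice}, those through very general points of $S_\tau$ lie in slices. So $\rho$ is not generically finite on $V$.

A test curve $C\subset V$ for $\rho$ has $K_Y\cdot C<0$. On the other hand, Lemma~\ref{L:adj} and Proposition~\ref{P:eff} give $K_Y\cdot C\ge0$. Hence $S_\tau$ survives on $Y_0$.
\end{proof}

\subsection{Flops}
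Let $L=A+\sum c_i\Delta_i$, where $A$ is a general effective ample $\bQ$-divisor, the sum is over $i_0\le i\le g/2$, and the $c_i$ are nonnegative rationals. For small $\epsilon>0$, run a minimal model program for $K_{Y_0}+\epsilon L_{Y_0}$ over $X$. All its steps are $K$-trivial. It ends with a $\bQ$-factorial model $Y(L)$ on which the trace of $L$ is nef over $X$.

\begin{prop}\label{P:flop}
Let $\tau=(4;i_1,\dots,i_8)$ be admissible, with $L\cdot B_\tau\ne0$. Then $S_\tau$ survives on $Y(L)$ if and only if $L\cdot B_\tau>0$.
\end{prop}

\begin{proof}
Suppose some step $Y\to Y'$ is the first to contain $S_\tau$ in its exceptional locus. As above, we get a test curve $C\subset V$, now with $K_Y\cdot C=0$ and $L_Y\cdot C<0$. By Lemma~\ref{L:adj} and Proposition~\ref{P:eff}, all $\Gamma_j\cdot C$ vanish, and the image $\bar C\subset\M_g$ is numerically a positive multiple of $B$. Therefore:
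\begin{itemize}
\item $(\Delta_{i_j})_Y\cdot C=\Delta_{i_j}\cdot\bar C$ for $j=1,\dots,8$;
\item $(\Delta_i)_Y\cdot C\ge0=\Delta_i\cdot\bar C$ for the other $i\ge i_0$;
\item $A_Y\cdot C\ge A\cdot\bar C$, by the negativity lemma.
\end{itemize}
So $L\cdot\bar C\le L_Y\cdot C<0$, and $L\cdot B<0$.

Conversely, suppose $S_\tau$ survives on $Y(L)$. Some pluricanonical divisor does not contain a general $B$, and it is then disjoint from $B$ because $K\cdot B=0$. Since $B$ lies in the smooth locus, $\M_g\dashrightarrow Y_0$ is an isomorphism near $B$, and $B$ is contracted in $X$. On a common resolution, the pull-back of $L_{Y_0}$ exceeds that of $L_{Y(L)}$ by an effective divisor not containing $B$. Since $L_{Y(L)}$ is nef over $X$, we get $L\cdot B\ge0$.
\end{proof}

\section{Tails of small genus}\label{S:small}

In this section we prove Theorem~\ref{T:strata}(2). Fix $i\ge1$ such that $\varphi$ does not contract $\Delta_i$.

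\subsection{Positivity on the tail}
Write $\d_{\rm sep}$ for the separating part of the boundary of $\M_{i,1}$.

\begin{lemma}\label{L:tail}
We have $i\ge12$, and the class $\Lambda=13\l-2\d+2\psi-7\d_{\rm sep}$ is pseudoeffective on $\M_{i,1}$.
\end{lemma}

\begin{proof}
For $1\le j\le11$ and $n=1,2$, a general $n$-pointed curve of genus $j$ moves in a pencil of integral curves on a smooth surface, with the marked points among the simple base points:
\[
\begin{array}{c|l|c|c}
j&\text{curves}&\l&\d\\\hline
1&\text{plane cubics}&1&12\\
2&\text{type }(2,3)\text{ on a quadric}&2&20\\
3,\dots,9,11&\text{on a K3 surface \cite{MM,Muk}}&j+1&6j+18\\
10&\text{on a K3 of genus }11\text{ blown up at a node \cite{FKPS}}&11&77
\end{array}
\]
Each marked point has $\psi$-degree one, so $13\l-2\d+2\psi\le-7$ in every case. These pencils may be used to test effective classes. Indeed, the stack of pointed integral curves with planar singularities is smooth, and its non-nodal locus has codimension at least two.

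Since $\Delta_i$ is not in the stable base locus, $13\l-2\d+2\psi$ is represented by an effective $\bQ$-divisor $E$ on $\M_{i,1}$. The table gives $i\ge12$.

If $i\le23$, each separating boundary divisor has a factor $\M_{j,n}$ with $j\le11$ and $n\le2$. Suppose $E$ contains that divisor with multiplicity $m$. Subtracting it and restricting to the factor gives an effective class of degree at most $m-7$ on the pencil. So $m\ge7$. If $i\ge24$, then $\Lambda$ is the sum of $2\mathfrak D$, a nef class and an effective boundary divisor.
\end{proof}

\subsection{The height class}
Put $k=i+4$ and $F=\M_{k,7}$. Let $F'\cong\M_{i,1}\times\M_{4,8}$ be the divisor of curves with an unmarked tail of genus $i$. On the universal curve over $F$, consider the class of degree zero
\[
\xi=\frac1{2i-1}\Bigl(\frac{2k-2}7\sum x_j-\o\Bigr).
\]
With the ample class $\kappa=\pi_*\bigl(c_1(\o(\sum x_j))^2\bigr)$, we have
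\[
\vartheta:=-\pi_*(\xi^2)=\Bigl(\frac{2k+5}{7(2i-1)}\Bigr)^2\psi-\frac{\kappa}{(2i-1)^2}.
\]
So $\psi/2-\vartheta$ is nef.

Consider an arc with smooth general fibre and nodes of thickness $\ell_\nu$. Its \emph{energy} $e$ is the minimum of $\sum\ell_\nu\phi_\nu^2$, taken over flows $\phi$ on the dual graph whose divergence is the multidegree of $\xi$. The flow across a node defining $F'$ has size one. For a complete curve $C$ meeting the interior, the Hodge index theorem says that $\vartheta\cdot C$ is at least the sum of the energies. Hence
\begin{equation}\label{E:hodge}
\psi\cdot C\ge2F'\cdot C .
\end{equation}

We also need the version over a smooth surface mapping to $\FM_{k,7}$, with normal crossing boundary $\bigcup Z_a$. Let $e(Z_a)$ be the energy of a general arc transverse to $Z_a$. Then
\begin{equation}\label{E:lear}
\vartheta-\sum e(Z_a)Z_a\quad\text{has nonnegative degree on every complete curve.}
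\end{equation}
Indeed, this class is the Lear extension of the N\'eron--Tate height bundle \cite{HdJ}. Its metric is semipositive, and it is continuous away from the crossing points of the boundary \cite[\S\S6, 13]{Hain}.

To bound the energy we exhibit a flow. Up to a unit flow along the edges of rational tails, the multidegree of $(2i-1)\xi$ is $2k-2$ times an average of differences of two vertices. Such a difference is carried by a flow of size at most $1$ on separating edges, at most $1/2$ on the others, and $0$ on loops: use two edge-disjoint paths in each $2$-edge-connected piece. Since $(2k-1)^2\le2(2i-1)^2$ for $i\ge12$, we obtain a flow with
\begin{equation}\label{E:flow}
\phi_\nu^2\le2\ \text{ on separating edges},\quad\phi_\nu^2\le\tfrac12\ \text{ on the others},\quad\phi_\nu=0\ \text{ on loops.}
\end{equation}

\subsection{A second adjunction}
Let $S$ be the stratum of admissible type $(k;i_1,\dots,i_7)$, and let $S'\subset S$ be the stratum of type $(4;i,i_1,\dots,i_7)$. Suppose $S'$ survives on a $\bQ$-factorial klt projective model $Y$. Let $V$ be as in Lemma~\ref{L:adj} for $S$, and let $V'$ be the normalization of the strict transform of $F'$ in $V$.

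\begin{prop}\label{P:second}
Every test curve $C\subset V'$ satisfies $K_Y\cdot C\ge0$.
\end{prop}

\begin{proof}
Put $N=\psi-F'$. Its restriction to $F'$ is the sum of all nine cotangent classes of the two factors. By Lemma~\ref{L:adj}, $K_Y|_V$ is the sum of $K_V$, the strict transform of $F'$, the trace $N_V$, and an effective divisor not containing that strict transform.

Restrict each term to $V'$. For terms that are not $\bQ$-Cartier, use Mumford's numerical pull-back on general surface sections of $V$. The different is effective, so up to $\bQ$-linear equivalence
\begin{equation}\label{E:second}
K_Y|_{V'}\ge K_{V'}+(N|_{F'})_{V'}+\sum_Z\varepsilon(Z)Z .
\end{equation}
The correction $\varepsilon(Z)$ is computed as follows. Cut $V$ by a general surface through a general point of the image of $Z$. Take a resolution $q$ of this surface which admits a morphism $p$ to $F$. Then $\varepsilon(Z)$ is the order of $q^*q_*p^*N-p^*N$ along the arc of $V'$ transverse to $Z$.

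Suppose $p^*N-G$ is $q$-nef, where $G$ is effective and does not contain the arc. The negativity lemma gives $q^*q_*p^*N-p^*N\ge-G$, so
\begin{equation}\label{E:G}
\varepsilon(Z)\ge-\ord G .
\end{equation}
We may construct $G$ after blowing up, and after passing to a finite cover which carries a family of curves.

Along the arc, consider the nodes of the two pointed curves of genus $i$ and $4$. Let $\ell_s$ be the total thickness of the separating nodes. Let $\ell_n$ be that of the nonseparating nodes which are not loops. We make two choices of $G$.

\emph{First choice.} Take $G=\sum e(Z_a)Z_a-p^*F'$. It is effective, and $p^*N-G$ is $q$-nef by \eqref{E:lear}. From \eqref{E:flow} we get, for every $Z$,
\begin{equation}\label{E:first}
\varepsilon(Z)\ge-2\ell_s-\ell_n/2 .
\end{equation}

\emph{Second choice.} Suppose $Z$ dominates $\M_{4,8}$. The evaluation map $\bigwedge^5\bE\to\psi_1\otimes\dots\otimes\psi_5$ vanishes on $F'$, since only four differentials live on the genus four side. Write the divisor of its ideal on the surface as $p^*F'+G$. As $\bE$ is nef, so is $p^*N-G$.

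Let $xy=s$ be the node defining $F'$. A differential which vanishes on the genus four side when $s=0$ has the form $f(x,y)\,dy$ near the node. On that side it equals $-sf(x,0)\,dx/x^2+O(s^2)$. On a general curve of genus four, five general points impose independent conditions on the differentials with at most a double pole at the node. So $\ord G$ is at most the least order, at the marked point, of a differential on the genus $i$ family.

This order is at most $\ell_s$. To see this, pass to the regular semistable model. Join the marked component by separating nodes to the nearest component which is not a smooth rational curve with only separating nodes. Twist $\o$ down by the vertical divisor whose multiplicity starts at zero there and increases by one at each node of the path. By duality, on the central fibre this twist has $h^1=1$ and the marked point is not a base point. Its sections therefore extend and give the required differential. Thus
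\begin{equation}\label{E:secondchoice}
\varepsilon(Z)\ge-\ell_s\qquad\text{if $Z$ dominates $\M_{4,8}$.}
\end{equation}

\emph{Conclusion.} Apply Lemma~\ref{L:disc} to $\FM_{i,1}\times\mathcal X$. By \eqref{E:R}, the right side of \eqref{E:second} is equivalent to $\Lambda_{V'}+\sum m(Z)Z$, where
\[
m(Z)=a(Z)+\varepsilon(Z)+\ord\Bigl(R+\sum_J|J|\,\d_{0,J}+7\d_{\rm sep}\Bigr).
\]
By Lemma~\ref{L:tail}, it suffices to show that $m(Z)\ge0$.

If $Z$ dominates $\M_{4,8}$, then $a(Z)\ge-3\ell_s$, and \eqref{E:secondchoice} gives $m(Z)\ge3\ell_s$.

Otherwise, mark quantities on the genus $i$ factor by $'$ and those on $\mathcal X$ by $''$. We claim that
\begin{equation}\label{E:claim}
a(Z)+\ord D+2\ord\d_1''\ge\ord\d'+\ell_n''/2 .
\end{equation}
Note that $\ell''_n\le\ord\d''$. If the monodromy on $\mathcal X$ is nontrivial, the claim follows from Lemmas~\ref{L:disc} and~\ref{L:twisted}. If it is trivial, then $\ord\d''$ is an integer, and there are three cases.
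\begin{itemize}
\item If $\ord\d''\ge2$, use Lemma~\ref{L:disc} and $\ord\d''-1\ge\ell_n''/2$.
\item If $\ord\d''=1$, the marked points avoid the single node. So $\ell_n''=0$, and Lemma~\ref{L:disc} suffices.
\item If $\ord\d''=0$, the image of $Z$ in $\mathcal X$ lies locally in a smooth hypersurface. Adding it to the boundary in the proof of Lemma~\ref{L:disc} gives $a(Z)\ge\ord\d'$.
\end{itemize}
This proves \eqref{E:claim}, whose right side is at least $\ell_n/2$. After $D+2\d_1''$ is removed, every separating boundary divisor still has coefficient at least two in $R+\sum|J|\d_{0,J}+7\d_{\rm sep}$. Now \eqref{E:first} gives $m(Z)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:strata}(2)]
We show that $S'$ survives on $Y_0$. Suppose it survives on $Y$ and lies in the exceptional locus of the next contraction $\rho$. By Proposition~\ref{P:second}, $\rho$ is generically finite on $V'$.

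A contracted rational curve passes through a general point of $V'$, and it lies in $V$ by Proposition~\ref{P:slice}. These curves must then sweep out $V$. So $\rho|_V$ has general fibre a curve $C$, and $V'$ dominates the image. Thus $F'\cdot C\ge1$ and $K_V\cdot C\ge-2$. By \eqref{E:hodge} and Lemma~\ref{L:adj}, $K_Y\cdot C\ge0$, a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{S:proofs}

\subsection{The Picard group}
\begin{proof}[Proof of Theorem~\ref{T:pic}]
A divisor contracted by $\varphi$ is uniruled \cite[Theorem A]{BBP}. By Proposition~\ref{P:uniruled} it lies in the boundary. Since $M_j$ is of general type for $j\ge22$, it is one of $\Delta_1,\dots,\Delta_{21}$. This gives the statement on the class group.

Let $H$ be $\bQ$-Cartier on $X$, and write $\varphi^*H=a\l-\sum b_i\d_i$. For small $\epsilon$ the classes $K_X\pm\epsilon H$ are ample. Hence the stable base loci of $K\pm\epsilon\varphi^*H$ lie in that of $K$. For $\tau$ as in Theorem~\ref{T:strata}, both classes are therefore nonnegative on a general $B_\tau$. Since $K\cdot B_\tau=0$, equation \eqref{E:B} gives
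\begin{equation}\label{E:rel}
ha-d_hb_0+\sum_{j=1}^8b_{i_j}=0 .
\end{equation}

Take $h=4$, and let $i,i'\in[g/20,g/5]$ with $|i-i'|\ge10$. Completing $(i+1,i')$ and $(i,i'+1)$ by the same six general entries gives two admissible types. So $b_{i+1}-b_i=b_{i'+1}-b_{i'}$, and $b_i$ is an affine function of $i$ on this interval.

Every $i\in[i_0,g/2+4]$ outside $[g/2-2,g/2)$ occurs in an admissible type whose other entries lie in that interval. So $b_i$ is affine on this larger set too. The symmetry $b_i=b_{g-i}$ now forces $b_i$ to be a constant $b$ for $i_0\le i\le g/2$.

The two cases of \eqref{E:rel} become
\[
4a-34b_0+8b=0,\qquad6a-47b_0+8b=0 .
\]
Hence $b_0=b$ and $a=13b/2$. Finally, if $i<i_0$ and $\Delta_i$ is not contracted, Theorem~\ref{T:strata}(2) and \eqref{E:rel} give $b_i=b$. So $\varphi^*H-\frac b2K$ is a combination of contracted divisors, and $H\sim_\bQ\frac b2K_X$.
\end{proof}

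\begin{proof}[Proof of Corollary~\ref{C:wall}]
The classes $\l$ and $\d_0$ remain independent modulo the separating boundary divisors. So neither $\l$ nor $\d$ is proportional to $K_X$ in the class group. A variety with quotient singularities is $\bQ$-factorial, and $K+\alpha\d$ is $\bQ$-Cartier on $\M_g(\alpha)$.
\end{proof}

\subsection{Counting minimal models}
\begin{proof}[Proof of Theorem~\ref{T:count}]
For every type with $h=4$ we have $(12\l-\d)\cdot B_\tau=22$. Take $A\sim_\bQ\frac4{11}(12\l-\d)$ and $c_i=1+x_i$ with $|x_i|<1$. Then
\[
L\cdot B_\tau=-\sum_{j=1}^8x_{i_j}.
\]
Let $Y\to Y(L)$ be a $\bQ$-factorial terminalization \cite{BCHM}. It is a minimal model. Its exceptional locus is a union of divisors which lie over the singular locus of $Y(L)$ and are contracted in $X$. No divisor of $\M_g$ containing an admissible $S_\tau$ is contracted in $X$. Hence $S_\tau$ survives on $Y$ if and only if it survives on $Y(L)$.

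By Proposition~\ref{P:flop}, the number of minimal models is therefore at least the number of regions of the arrangement of hyperplanes $\sum_jx_{i_j}=0$, for $\tau$ admissible.

Put $q=\lceil\log g\rceil$. Let $I$ consist of the multiples of $q$ below $g/2$ and the integers in $[q,g/q]$. Fix $m\in[g/q,g/2-5]$ not in $I$; there are $g/2-o(g)$ such $m$. We complete $i_1=m$ to a type with its other entries in $I$, as follows.

Choose $i_2,\dots,i_6$ among the multiples of $q$ within $g/100$ of $(g-m)/6$. Choose $i_8\in[q,g/q]$ congruent to $g-4-m$ modulo $q$. Then $i_7$ is determined and lies in $I$. The number of choices is at least a constant times $g^6/q^7$. Each resonance confines the six free entries to boundedly many hyperplanes, so only $O(g^5)$ choices are resonant. We obtain $g^{6-o(1)}$ different seven-element subsets of $I$.

Fix general values of $x_i$ for $i\in I$. As $x_m$ varies, it crosses $g^{6-o(1)}$ hyperplanes at distinct points, and the variables $x_m$ are independent of one another. Since the arrangement is central, we may rescale to arrange $|x_i|<1$. The number of regions is thus at least
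\[
\bigl(g^{6-o(1)}\bigr)^{g/2-o(g)}=g^{(3-o(1))g}.\qedhere
\]
\end{proof}

\end{document}
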